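\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\mr}{{\mathbb R}}
\newcommand{\mc}{{\mathbb C}}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\hil}{\mathcal{H}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ran}{\operatorname{Ran}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[An interlacing theorem for normal operators]{An interlacing theorem for normal operators and its application to eigenvalue estimates and normal compressions}
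\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For bounded normal operators $A,B$ with $\rank(B-A)\leq r$ we show that the discrete eigenvalues of $A$ and $B$ interlace along a real algebraic curve
$$\sum_{j,k=0}^r c_{jk}z^j\overline z^k=0,$$
and that they are subject to no other restriction. We apply this to obtain a sharp inequality of Kato type and to solve the imbedding problem of Fan and Pall for normal matrices in every codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ and $B$ be bounded operators on a complex separable Hilbert space $\hil$ whose difference is compact. Their essential spectra agree, so it remains to compare their discrete spectra $\sigma_d(A)$ and $\sigma_d(B)$, which we always regard as multisets. For selfadjoint operators Kato \cite{Kato87} proved that
\begin{equation}\label{eq:kato}
\sum_j|\alpha_j-\beta_j|^p\leq\|B-A\|_{\mathcal S_p}^p,\qquad p\geq1,
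\end{equation}
for suitable \emph{extended enumerations} $\{\alpha_j\},\{\beta_j\}$. These are sequences listing the discrete eigenvalues according to multiplicity, into which boundary points of the essential spectrum may be inserted. If the perturbation is measured by its rank, then more is known than an estimate: one can say exactly which eigenvalues occur.

\begin{thm}[Weyl; Thompson \cite{Thompson}]\label{thm:weyl}
Two multisets $\ca,\cb$ of $n$ real numbers are the spectra of hermitian matrices $A,B$ with $\rank(B-A)\leq r$ if and only if
\begin{equation}\label{eq:count}
|\#(\ca\cap I)-\#(\cb\cap I)|\leq r
\end{equation}
for every interval $I$.
\end{thm}

For $r=1$ this says that the eigenvalues interlace. The purpose of this paper is to prove the corresponding theorem for normal operators, for every $r$ and in finite as well as infinite dimension.

Let us review what is known beyond the selfadjoint case. Inequality (\ref{eq:kato}) persists if $A$, $B$ and $B-A$ are normal (Bhatia and Davis \cite{BD}), and up to a constant if $A$ and $B$ are unitary (Bhatia and Sinha \cite{BS}). Bouldin \cite{Bouldin} estimated the distances of the eigenvalues of $B$ from $\sigma(A)$ for normal operators and $p\geq2$. Hansmann \cite{Hansmann} estimated their distances from the numerical range of $A$ for arbitrary operators and $p\geq1$. Exact descriptions are scarce. The normality preserving perturbations are understood if they have rank one, where one is led to lines and circles (Ionascu \cite{Ionascu}), and those which are themselves normal are studied in \cite{RB}. The next example shows how circles enter.

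\begin{ex}\label{ex:shift}
Let $C(x)$ be the $n\times n$-matrix with ones on the superdiagonal, the entry $x$ in the lower left corner, and zeros elsewhere. Then $A=C(1)$ and $B=C(-1)$ are unitary, $\rank(B-A)=1$, and their eigenvalues, the $n$th roots of $1$ and of $-1$, alternate on the unit circle. For all enumerations we have $\sum_j|\alpha_j-\beta_j|\geq2n\sin(\pi/2n)$. This tends to $\pi$ as $n\to\infty$, whereas $\|B-A\|_{\mathcal S_1}=2$.
\end{ex}

An obvious candidate for a normal version of Theorem \ref{thm:weyl} is obtained by letting $I$ run through all disks. Glebsky and Rivera \cite{GR} showed that this condition is necessary. They asked whether it is sufficient, and proved that it is for hermitian and for unitary matrices. In general it is far from sufficient: there are spectra which satisfy it with $r=3$ but require a perturbation of rank at least $\sqrt{2n+1}-1$ (see the Appendix).

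Instead of counting eigenvalues we will therefore keep the notion of interlacing, and replace the real line by an algebraic curve depending on $A$ and $B$. The resulting theorem is stated in the next section. It gives a sharp substitute for (\ref{eq:kato}) at $p=1$. It also settles a problem which Fan and Pall \cite{FP} solved in codimension one in 1957, namely to determine when a normal matrix is a compression of another normal matrix.

\section{An interlacing theorem for normal operators}\label{sec:main}

By a \emph{curve of bidegree $r$} we mean a real-valued polynomial
\begin{equation}\label{eq:curve}
Q(z)=\sum_{j,k=0}^rc_{jk}z^j\overline z^k,\qquad Q\not\equiv0,
\end{equation}
together with its zero set $\Gamma\subset\mc$. The leading coefficients may vanish, and $Q$ may be reducible or have multiple factors. Lines and circles have bidegree $1$, and all conics have bidegree $2$.

Let $S$ be a compact, possibly empty, subset of the Riemann sphere $\sph$. A \emph{configuration outside $S$} is a multiset $\ca\subset\sph\setminus S$, with finite multiplicities $m_\ca(z)$, which has no accumulation point outside $S$.

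Let us remove from $\Gamma$ the set $S$ and a further set without accumulation points in $\sph\setminus S$, in such a way that the rest splits into smooth open arcs along each of which $Q$ vanishes to a constant order $m$. We take $m$ copies of each such arc and give every copy a direction. Such a choice will be called an \emph{orientation} of the curve outside $S$. For $z\in\sph\setminus S$ we let $\delta(z)$ be the number of directed arcs ending at $z$ minus the number of those starting at $z$.

\begin{defn}
Two configurations $\ca,\cb$ \emph{interlace on the curve outside $S$} if there is an orientation such that
\begin{equation}\label{eq:balance}
\delta(z)=2\big(m_\cb(z)-m_\ca(z)\big)
\end{equation}
for all $z\in\sph\setminus S$. For $S=\emptyset$ we just say that they interlace on the curve.
\end{defn}

Common points of $\ca$ and $\cb$ play no role in (\ref{eq:balance}), and all other points have to lie on the curve. The notion is invariant under M\"obius transformations, since $|cz+d|^{2r}Q(\frac{az+b}{cz+d})$ is again of the form (\ref{eq:curve}).

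\begin{ex}
Let $S=\emptyset$. If $\Gamma$ is compact and $\nabla Q\neq0$ on $\Gamma$, then two disjoint configurations interlace exactly when their points are simple, lie on $\Gamma$, and alternate around each of its ovals. If $Q=(\Im z)^r$, then two real multisets of equal size interlace exactly when (\ref{eq:count}) holds.
\end{ex}

The following theorem is our main result.

\begin{thm}\label{thm:main}
Let $S\subset\mc$ be compact, let $\ca,\cb\subset\mc$ be configurations outside $S$ and let $r\geq0$ be an integer. Then the following are equivalent.
\begin{enumerate}
\item[(i)] There exist bounded normal operators $A,B$ with essential spectrum $S$ such that $\sigma_d(A)=\ca$, $\sigma_d(B)=\cb$ and $\rank(B-A)\leq r$.
\item[(ii)] $\ca$ and $\cb$ interlace outside $S$ on a curve of bidegree $r$.
\end{enumerate}
\end{thm}

The case $S=\emptyset$ is that of matrices. The proofs of this theorem and of the theorems in the next two sections are given in Section \ref{sec:proofs}.

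The curve can be computed from the operators. With $K=B-A$ put
\begin{equation}\label{eq:M}
M(z)=\frac1{2i}\big[(A-z)^*(B-z)-(A-z)(B-z)^*\big].
\end{equation}
The normality of $A$ and of $B$, respectively, gives
\begin{equation}\label{eq:M2}
2iM(z)=(A-z)^*K-(A-z)K^*=K(B-z)^*-K^*(B-z).
\end{equation}
Hence $M(z)$ maps into the finite-dimensional space $E=\ran K+\ran K^*$ and vanishes on $E^\perp$. So we can regard it as a matrix on $E$, and this matrix depends only on $K$ and on the compression of $A$ to $E$. Let $q=\max_z\rank M(z)$. We will show that in (ii) one can take
\begin{equation}\label{eq:Q}
\begin{split}
Q={}&\text{the greatest common divisor of the real and}\\
&\text{imaginary parts of all $q\times q$-minors of $M(z)$,}
\end{split}
\end{equation}
with $Q=1$ if $K=0$. The coefficients of $z$ and $\overline z$ in $2iM(z)$ are $K^*$ and $-K$. Thus all minors have degree at most $\rank K$ in each of $z$ and $\overline z$, and so does $Q$.

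\begin{rem}
The pencil $M$ is modeled on the one defining the discriminant curve of two commuting non-selfadjoint operators in the theory of Liv\v sic \cite{LKMV}. Recovering matrices from divisors on a real curve is a technique familiar from Vinnikov's work on determinantal representations \cite{Vinnikov}. We use these ideas, but none of the results of these works.
\end{rem}

\begin{rem}
By M\"obius invariance, the implication (i)$\Rightarrow$(ii) extends to unbounded normal operators whose resolvents at some point differ by an operator of rank $r$, with $\infty$ included in $S$. The normality of both operators is essential, since a rank one perturbation of a matrix with simple eigenvalues can have any spectrum. Perturbations of infinite rank are not treated in this paper.
\end{rem}

\section{Application to eigenvalue estimates}

A curve of bidegree $r$ has bounded length on the sphere, and interlacing eigenvalues can be paired along it. This leads to the following variant of Kato's inequality, in which $B-A$ need not be normal.

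\begin{thm}\label{thm:estimate}
Let $A,B$ be bounded normal operators such that $B-A$ has finite rank. Then there are extended enumerations $\{\alpha_j\},\{\beta_j\}$ of their discrete eigenvalues such that
\begin{equation}\label{eq:estimate}
\sum_j|\alpha_j-\beta_j|\leq\pi\,\rank(B-A)\,\max(\|A\|,\|B\|).
\end{equation}
In particular, $\sum_{\lambda\in\sigma_d(B)}\dist(\lambda,\sigma(A))$ obeys the same bound.
\end{thm}

\begin{rem}
Direct sums of the matrices in Example \ref{ex:shift} show that the constant $\pi$ is optimal for every positive rank. The exponent $1$ is optimal as well. Indeed, distribute the points $1/\log k$, $k\geq2$, alternately to $\ca$ and $\cb$, and let $S=\{0\}$. Then Theorem \ref{thm:main} yields a rank one perturbation with $\sum_{\lambda\in\sigma_d(B)}\dist(\lambda,\sigma(A))^p=\infty$ for all $p\in(0,1)$.
\end{rem}

\section{Application to normal compressions}

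Let $\ca,\cb\subset\mc$ be multisets of $n-k$ and $n$ points. We call $\ca$ \emph{imbeddable} in $\cb$ if some normal matrix with spectrum $\cb$ has a normal principal submatrix with spectrum $\ca$. Fan and Pall \cite{FP} showed that for real spectra this is equivalent to Cauchy's interlacing inequalities. For complex spectra they solved the case $k=1$: once common points are deleted, $\ca$ and $\cb$ have to lie on a line and to alternate on it. For $k\geq2$ necessary conditions and special cases were obtained by Carlson and de S\'a \cite{CS}, Queir\'o and Duarte \cite{QD} and Holbrook et al. \cite{HMP}, but to our knowledge no characterization has been found.

\begin{thm}\label{thm:FP}
Let $\ca,\cb\subset\mc$ be multisets of $n-k$ and $n$ points, where $1\leq k<n$. Then $\ca$ is imbeddable in $\cb$ if and only if there is a non-zero real polynomial in $\Re z,\Im z$ of total degree at most $k$ whose curve has an orientation satisfying (\ref{eq:balance}) for all $z\in\mc$.
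\end{thm}

For $k=1$ this is the theorem of Fan and Pall. In general, summing (\ref{eq:balance}) over $\mc$ shows that the curve has $2k$ unbounded ends, the largest number possible, and that all of them are directed inwards. Since a conic with four ends is a hyperbola or a pair of lines, the next case reads as follows.

\begin{cor}
Let $k=2$. Suppose that $\ca$ and $\cb$ are disjoint and that $\ca\cup\cb$ is not contained in a union of two lines. Then $\ca$ is imbeddable in $\cb$ if and only if all points are simple, lie on a hyperbola, and alternate on each of its two branches, beginning and ending with a point of $\cb$.
\end{cor}

Moreover, an eigenvalue of the large matrix which is not on the curve must be inherited by the submatrix. This gives a rigidity statement whose hypothesis holds for generic spectra.

\begin{cor}
Let $B$ be a normal $n\times n$-matrix with simple eigenvalues, of which at most $k(k+3)/2$ lie on any curve of total degree $k$. Then every normal principal submatrix of size $n-k$ shares at least $n-k(k+3)/2$ eigenvalues with $B$.
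\end{cor}

\section{Proofs}\label{sec:proofs}

Let us first recall some standard facts on real curves, see, e.g., \cite{BCR,Forster}. Write $Q$ as a product of irreducible real polynomials in $x_1=\Re z$ and $x_2=\Im z$, repeated according to multiplicity, and discard the factors with only finitely many real zeros. Each remaining factor is irreducible over $\mc$. It therefore defines a compact connected Riemann surface $\Sigma$, on which complex conjugation induces an antiholomorphic involution $\tau$. The fixed point set $\Sigma_\mr$ of $\tau$ is a finite union of circles. The function $z=x_1+ix_2$ is meromorphic on $\Sigma$ and, apart from finite sets, it maps $\Sigma_\mr$ bijectively onto the real zero set of the factor. Its degree is the degree of the factor in $\overline z$, so these degrees add up to at most $r$.

In particular, the number of arc ends at any point is even, and at a finite point it is at most twice the order of vanishing of $Q$ there. An orientation with $S=\emptyset$ lifts to the circles of all these surfaces, where it changes direction at finitely many \emph{sources} and \emph{sinks}. These alternate on each circle, and
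\begin{equation}\label{eq:lift}
\tfrac12\delta(w)=\#\{\text{sinks over }w\}-\#\{\text{sources over }w\},\qquad w\in\sph.
\end{equation}

\subsection*{Proof of Theorem \ref{thm:main} for matrices: necessity}

Let $A,B$ be normal $n\times n$-matrices with $A\neq B$. We show that their spectra interlace on the curve (\ref{eq:Q}). The argument follows the usual way of orienting a Maslov cycle by the jumps of a signature.

Polynomials in two variables without a common factor have only finitely many common zeros. Hence there is a finite set $X\subset\mc$ such that, locally on $\mc\setminus X$, the $q$th exterior power of $M$ satisfies
\begin{equation}\label{eq:wedge}
\|\Lambda^qM(z)\|\asymp|Q(z)|.
\end{equation}
The matrix (\ref{eq:M}) does not change if $A$, $B$ and $z$ are multiplied by the same unimodular number. So we may assume that $\Gamma$ contains no horizontal line, and that distinct points of $\sigma(A)\cup\sigma(B)$ have distinct imaginary parts. Let $L$ be the union of the horizontal lines through these points.

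Write $A=A_1+iA_2$ and $B=B_1+iB_2$ with hermitian $A_j,B_j$. Then
$$M(z)=(A_1-x_1)(B_2-x_2)-(A_2-x_2)(B_1-x_1).$$
Since $A_1$ commutes with $A_2$, and $B_1$ with $B_2$, for $z\notin L$ the matrix
\begin{equation}\label{eq:Delta}
\begin{split}
\Delta(z)&=(A_2-x_2)^{-1}M(z)(B_2-x_2)^{-1}\\
&=(A_1-x_1)(A_2-x_2)^{-1}-(B_1-x_1)(B_2-x_2)^{-1}
\end{split}
\end{equation}
is hermitian. Outside $\Gamma\cup L\cup X$ it has rank $q$, so its signature (the number of positive minus the number of negative eigenvalues) is locally constant there.

We regard $\Gamma\cup L\cup X$ as a finite graph with smooth, possibly unbounded, edges. Its vertices are to include $X$, the eigenvalues and the points where different components of the curve meet. To a directed edge we assign the weight
$$c=\tfrac12\big(\text{signature on its right}-\text{signature on its left}\big).$$
Going once around a vertex we see that
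\begin{equation}\label{eq:kirchhoff}
\text{the weights of the edges directed away from a vertex add up to }0.
\end{equation}
It remains to compute the weights.

Consider first an edge in $\Gamma$ along which $Q$ vanishes to order $m$, and cross it on a short transversal segment with parameter $t$. By Rellich's theorem (\cite{KatoBook}, Section II.6) the eigenvalues of $\Delta$ can be chosen analytic in $t$. Exactly $q$ of them do not vanish identically. By (\ref{eq:wedge}) and (\ref{eq:Delta}) their product vanishes to order exactly $m$ at the crossing. Those vanishing to odd order contribute $\pm1$ to $c$, and the others contribute nothing. Hence
\begin{equation}\label{eq:weight}
|c|\leq m\qquad\text{and}\qquad c\equiv m\pmod2.
\end{equation}
We obtain an orientation of the curve by directing $(m+c)/2$ copies of the edge forwards and $(m-c)/2$ copies backwards.

Next, consider the horizontal line through $w\in\sigma(A)\cup\sigma(B)$, and cross it vertically at a point which is not a vertex. Let $P_A,P_B$ be the orthogonal projections onto $\ker(A-w)$ and $\ker(B-w)$. The hermitian matrix $(x_2-\Im w)\Delta$ is analytic in $x_2$, and at the crossing it equals
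$$(x_1-\Re w)(P_A-P_B).$$
Its eigenvalue branches which are non-zero at the crossing give eigenvalues of $\Delta$ with a simple pole, and these change sign. The other eigenvalues of $\Delta$ are analytic at the crossing and do not change sign. Indeed, $M$ has rank $q$ there, so the identity $M=(A_2-x_2)\Delta(B_2-x_2)$ shows that the $q$ non-zero eigenvalues of $\Delta$ stay away from $0$.

The signature of $P_A-P_B$ equals its trace $m_\ca(w)-m_\cb(w)$. This is because $P_A-P_B$ anticommutes with $P_A+P_B-1$ and the squares of these two matrices add up to $1$, so that the eigenvalues other than $0,\pm1$ come in pairs of opposite sign. It follows that both half-lines, when directed away from $w$, have the constant weight $m_\cb(w)-m_\ca(w)$.

At a vertex $z$ the edges in $\Gamma$ contribute $-\delta(z)$ to the sum in (\ref{eq:kirchhoff}), and the edges in $L$ contribute $2(m_\cb(z)-m_\ca(z))$. This proves (\ref{eq:balance}) on $\mc$. It then holds at $\infty$ too, since both of its sides sum to zero over $\sph$. \qed

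\subsection*{Proof of Theorem \ref{thm:main} for matrices: sufficiency}

The main ingredient is the following lemma. The first step of its proof is a form of Witt's theorem on the signs of real algebraic functions \cite{Witt}.

\begin{lemma}\label{lem:RR}
Let $\Sigma$ be a compact connected Riemann surface with an antiholomorphic involution $\tau$. Let $a_1,\dots,a_n,b_1,\dots,b_n\in\Sigma_\mr$ be distinct points such that the $a$'s and $b$'s alternate on each circle of $\Sigma_\mr$. Let $\varphi$ be a meromorphic function without poles at these points. Then there are normal $n\times n$-matrices $A,B$ with eigenvalues $\varphi(a_j)$ and $\varphi(b_j)$, respectively, such that $\rank(B-A)\leq\deg\varphi$.
\end{lemma}

\begin{proof}
For a meromorphic function or differential $f$ put $f^\tau=\overline{\tau^*f}$, and call $f$ real if $f^\tau=f$. Let $P$ be the divisor $\sum_ja_j+\sum_jb_j$.

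We first construct a real meromorphic differential $\eta$ without zeros on $\Sigma_\mr$ whose only poles on $\Sigma_\mr$ are simple poles at the $a_j$, with positive residues, and at the $b_j$, with negative residues. Since the points alternate, there is a continuous, nowhere vanishing real $1$-form $\eta_0$ on $\Sigma_\mr\setminus P$ which equals $dt/t$ near each $a_j$ and $-dt/t$ near each $b_j$. Here $t$ is a real local coordinate centered at the point.

Fix $o\in\Sigma\setminus\Sigma_\mr$. Let $R$ be the algebra of real meromorphic functions with poles only at $o$ and $\tau o$. Let $W$ be the $R$-module of real meromorphic differentials which, apart from $o$ and $\tau o$, have at most simple poles at the points of $P$. By the Riemann--Roch theorem and the symmetrization $f\mapsto(f+f^\tau)/2$, the algebra $R$ separates the points of $\Sigma_\mr$, and the continuous real functions $\eta/\eta_0$, $\eta\in W$, have no common zero on $\Sigma_\mr$. By the Stone--Weierstrass theorem the closure of the set of these functions is an ideal of $C(\Sigma_\mr,\mr)$, and having no common zero it contains $1$. So some $\eta\in W$ satisfies $\eta/\eta_0>0$, as required.

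The remaining zeros and poles of $\eta$ come in conjugate pairs. Hence its divisor has the form
$$(\eta)=D+\tau D-P,\qquad\deg D=g-1+n,$$
where $D$ is supported outside $\Sigma_\mr$ and $g$ is the genus. As usual, let $\mathcal L(D)$ be the space of meromorphic functions $f$ with $(f)+D\geq0$. For $f\in\mathcal L(D)$ the differential $ff^\tau\eta$ has at most simple poles, all of them in $P$. So the residue theorem gives
\begin{equation}\label{eq:norm}
\|f\|^2:=\sum_j|\operatorname{Res}_{a_j}\eta|\,|f(a_j)|^2=\sum_j|\operatorname{Res}_{b_j}\eta|\,|f(b_j)|^2.
\end{equation}
This makes $\hil=\mathcal L(D)/\mathcal L(D-P)$ a Hilbert space. Since $D-P=(\eta)-\tau D$ and $\dim\mathcal L(D)=\dim\mathcal L(\tau D)$, the Riemann--Roch theorem shows that
$$\dim\hil=\dim\mathcal L(\tau D)-\dim\mathcal L((\eta)-\tau D)=\deg D-g+1=n.$$
By (\ref{eq:norm}), evaluation at the $a_j$ is therefore a unitary map of $\hil$ onto a weighted $\mc^n$, and so is evaluation at the $b_j$. Let $A$ be multiplication by $\varphi(a_j)$ in the first representation, and let $B$ be multiplication by $\varphi(b_j)$ in the second. Both are normal and have the required eigenvalues.

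If $f$ and $\varphi f$ both belong to $\mathcal L(D)$, then $A[f]=[\varphi f]=B[f]$. This applies to all $f\in\mathcal L(D-(\varphi)_\infty)$, where $(\varphi)_\infty$ is the polar divisor of $\varphi$, and this space has codimension at most $\deg\varphi$ in $\mathcal L(D)$.
\end{proof}

We also need to remove common eigenvalues. This is done by the usual feedback reduction of a unitary matrix.

\begin{lemma}\label{lem:cancel}
Let $A,B$ be normal $n\times n$-matrices with a common eigenvalue $w$. Then there are normal matrices $A',B'$ of size $n-1$, whose spectra are those of $A,B$ with one copy of $w$ deleted, such that $\rank(B'-A')\leq\rank(B-A)$.
\end{lemma}

\begin{proof}
Choose unit vectors with $Ae=we$, $Bf=wf$ and $\langle e,f\rangle\neq1$, and let $N=(e-f)^\perp$. Neither $e$ nor $f$ lies in $N$, so the orthogonal projections $T_e:N\to e^\perp$ and $T_f:N\to f^\perp$ are bijective. Moreover, $\|T_ev\|=\|T_fv\|$ for $v\in N$, and we equip $N$ with this norm. Then $A'=T_e^{-1}AT_e$ and $B'=T_f^{-1}BT_f$ are normal and have the stated spectra.

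If $v\in N$ and $Av=Bv$, then
$$\langle Av,e\rangle=w\langle v,e\rangle=w\langle v,f\rangle=\langle Bv,f\rangle.$$
Thus $Av\in N$, and $A'v=Av=Bv=B'v$. These vectors $v$ form a subspace of codimension at most $\rank(B-A)$ in $N$.
\end{proof}

Now let $\ca,\cb\subset\mc$ interlace on a curve of bidegree $r$, and lift the orientation to the Riemann surfaces of its factors. Choose $z_0\in\mc\setminus(\ca\cup\cb)$ over which there is no source or sink. On every surface containing sources and sinks we apply Lemma \ref{lem:RR} to them, with $\varphi=(z-z_0)^{-1}$, and we form the direct sum. This gives two normal matrices whose difference has rank at most $r$.

By Lemma \ref{lem:cancel} we can delete all their common eigenvalues. By (\ref{eq:balance}) and (\ref{eq:lift}), the remaining matrices $A',B'$ have the spectra $\varphi(\ca')$ and $\varphi(\cb')$, where $\ca',\cb'$ are $\ca,\cb$ with the common points deleted. In particular, they are invertible. The normal matrices $z_0+A'^{-1}$ and $z_0+B'^{-1}$ have the spectra $\ca',\cb'$, and their difference has rank at most $r$. Adding to both the diagonal matrix of the common points as a direct summand, we obtain (i). \qed

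\subsection*{Proof of Theorem \ref{thm:main} for operators}

Let $S\neq\emptyset$. Both implications will be reduced to the matrix case in the same way.

Let $A$ be a bounded normal operator, let $E\subset\hil$ be finite-dimensional, and let $B=A+K$, where $K$ acts in $E$ and vanishes on $E^\perp$. Let $F$ be the compression to $E$ of the spectral measure of $A$. Conversely, every compactly supported positive matrix measure $F$ with $F(\mc)=1_E$ arises in this way from the operator $A_F$ of multiplication by $z$ in $L^2(F)\supset E$. The multiplicity of $w$ as an eigenvalue of $A_F$ is $\rank F(\{w\})$. We will use two facts.
\begin{enumerate}
\item[(a)] Since $[B^*,B]=[A^*,K]+[K^*,A]+[K^*,K]$, the trace of $[B^*,B]^2$ is a polynomial in the entries of $K$, of $K^*$ and of the moments $\int w^j\overline w^k\,dF(w)$ with $j+k\leq2$. The operator $B$ is normal exactly when this polynomial vanishes.
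\item[(b)] If $B$ is normal, then by the Weinstein--Aronszajn formula (\cite{KatoBook}, Section IV.6) the function
$$d(z)=\det\Big(1_E+K\int\frac{dF(w)}{w-z}\Big)$$
is meromorphic on $\sph\setminus\sigma_{ess}(A)$. Its order at $z$ is the multiplicity of $z$ as an eigenvalue of $B$ minus that as an eigenvalue of $A$.
\end{enumerate}

\emph{(i)$\Rightarrow$(ii).} Let $K=B-A\neq0$ and $E=\ran K+\ran K^*$. For each $N\geq2$ there is a positive matrix measure $F_N$, supported on a finite subset of $\sigma(A)$, which has the same moments as $F$ up to degree $N$. This is Tchakaloff's argument: after division by $\dim E$, the vector of these moments lies in the closed convex hull of the compact set
$$\big\{\big(w^j\overline w^k\langle\cdot,v\rangle v\big)_{j+k\leq N}:\ w\in\sigma(A),\ v\in E,\ \|v\|=1\big\},$$
and in finite dimension the convex hull of a compact set is closed.

By (a), the matrices $A_N=A_{F_N}$ and $B_N=A_N+K$ are normal. They have the same pencil $M$ on $E$ as $A,B$. So their spectra interlace on the curve (\ref{eq:Q}), which does not depend on $N$. Moreover, $F_N\to F$ weakly, so the corresponding functions $d_N$ converge to $d$ locally uniformly on $\sph\setminus\sigma(A)$.

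Cut $\Gamma\setminus S$ into smooth arcs as in Section \ref{sec:main}, with all points of $(\ca\cup\cb)\cap\Gamma$ among the cuts, and fix a reference direction on each arc. For the $N$th orientation let $c_N$ be the number of copies directed forwards minus the number directed backwards. On a compact subarc, $d_N$ has no zeros or poles once $N$ is large, and then $c_N$ is constant there by (b) and (\ref{eq:balance}). Along a diagonal subsequence, $c_N$ thus converges on every arc to a constant satisfying (\ref{eq:weight}). These constants define an orientation outside $S$.

Given $z\in\sph\setminus S$, take a small disk around $z$. For the $N$th orientation, the number of directed arcs entering the disk minus the number of those leaving it is twice the sum of the orders of $d_N$ in the disk. By the argument principle we obtain in the limit that $\delta(z)$ is twice the order of $d$ at $z$. By (b), this is (\ref{eq:balance}).

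\emph{(ii)$\Rightarrow$(i).} We begin with a truncation of the orientation.

\begin{lemma}\label{lem:trunc}
Let $S\subset\mc$ be compact and non-empty, and let $\ca,\cb\subset\mc$ be disjoint configurations interlacing on a curve outside $S$. Then for every $N\geq1$ there are disjoint finite multisets $\ca_N,\cb_N\subset\mc$ which interlace on the same curve and agree with $\ca,\cb$ on $\{z:\dist(z,S)>1/N\}$.
\end{lemma}

\begin{proof}
Cover $S$ by finitely many open disks of radius $1/N$ centered in $S$. Outside their closures we keep the given orientation, which involves only finitely many arcs there. The rest of $\Gamma$ is semialgebraic, so we can cut it into finitely many arcs, and we direct their copies arbitrarily. The new function $\delta$ has even values, and we define $\ca_N,\cb_N$ by (\ref{eq:balance}).
\end{proof}

It suffices to treat disjoint $\ca,\cb$, and to find normal operators with $\rank(B-A)\leq r$ whose essential spectrum is contained in $S$ and whose eigenvalues outside $S$ are $\ca$ and $\cb$. Indeed, we can afterwards add to both, as a direct summand, a normal operator with essential spectrum $S$ having the common points as its discrete eigenvalues.

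By the matrix case, $\ca_N,\cb_N$ are the spectra of normal matrices $A_N$ and $B_N=A_N+K_N$ with $\rank K_N\leq r$. Their norms are bounded uniformly in $N$. Passing to a subsequence, we can identify all spaces $\ran K_N+\ran K_N^*$ with one Hilbert space $E$ of dimension at most $2r$. We can also assume that $K_N\to K$ and that the compressed spectral measures $F_N$ converge weakly to some $F$. Put $A=A_F$ and $B=A+K$. Then $\rank K\leq r$, and $B$ is normal by (a).

Near a point $z\notin S$ and for large $N$, the measure $F_N$ is concentrated at $z$ and has rank at most $m_\ca(z)$. So the same holds for $F$. Hence $\sigma_{ess}(B)=\sigma_{ess}(A)\subset S$, and the multiplicity $m_A(z)$ of $z$ as an eigenvalue of $A$ is at most $m_\ca(z)$. Furthermore, $d_N\to d$ locally uniformly outside $S\cup\ca$. So (b) and the argument principle give
$$m_B(z)-m_A(z)=m_\cb(z)-m_\ca(z),\qquad z\notin S.$$
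As $0\leq m_A\leq m_\ca$, $m_B\geq0$ and $m_\ca m_\cb=0$, this forces $m_A=m_\ca$ and $m_B=m_\cb$ outside $S$. \qed

\subsection*{Proof of Theorem \ref{thm:estimate}}

We may assume that $\max(\|A\|,\|B\|)=1$. Identify $\sph$ with the unit sphere by stereographic projection, and let $\rho$ be the geodesic distance. For $|z|,|w|\leq1$ we have
$$|z-w|\leq\frac{2|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}\leq\rho(z,w).$$
So it suffices to achieve $\sum_j\rho(\alpha_j,\beta_j)\leq\pi r$, where $r=\rank(B-A)$. We pair common eigenvalues with each other. By Theorem \ref{thm:main}, the remaining configurations $\ca,\cb$ interlace outside $S=\sigma_{ess}(A)$ on a curve of bidegree $r$.

A circle which is not contained in the curve meets it at most $2r$ times, counting multiplicities, as one sees by mapping the circle to the real line. By Crofton's formula \cite{Santalo}, the length of a spherical curve is $\pi$ times the mean number of its intersections with a great circle. So our curve, counted with multiplicity, has length at most $2\pi r$.

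Suppose first that $S=\emptyset$, and lift the orientation. On each circle we pair every source with the next sink, or every source with the previous sink, whichever uses less length. The distances of these pairs add up to at most $\pi r$. If both a source and a sink lie over a point $w$, we replace two pairs $(\alpha,w),(w,\beta)$ by $(\alpha,\beta)$, or delete a pair $(w,w)$. This does not increase the sum. By (\ref{eq:lift}) we end with a pairing of $\ca$ and $\cb$.

If $S\neq\emptyset$, we apply this to the multisets $\ca_N,\cb_N$ of Lemma \ref{lem:trunc}. After passing to a diagonal subsequence, every element of $\ca$ or $\cb$ either has a fixed partner in the other configuration for all large $N$, or has partners whose distance to $S$ tends to zero. In the first case we keep that partner. In the second case we pair the element with a $\rho$-nearest point of $S$, which is a boundary point of $S$. By Fatou's lemma the distances of all these pairs add up to at most $\pi r$. \qed

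\subsection*{Proof of Theorem \ref{thm:FP}}

After a translation we may assume that $0\notin\ca\cup\cb$. We claim that $\ca$ is imbeddable in $\cb$ if and only if there are normal $n\times n$-matrices $A',B'$ with $\rank(B'-A')\leq k$ such that $B'$ has the spectrum $\cb^{-1}$, and $A'$ has the spectrum $\ca^{-1}$ together with $k$ zeros.

Indeed, let $A=P_0B|_{\hil_0}$ be a normal compression of $B$, where $P_0$ is the orthogonal projection onto a subspace $\hil_0$ of codimension $k$. Then $A'=A^{-1}\oplus0$ and $B'=B^{-1}$ agree on $B\hil_0$, since $A'Bv=v=B'Bv$ for $v\in\hil_0$. Conversely, let $A',B'$ be given and put $\hil_0=\ran A'$. The invertible matrix $B'$ maps $\ker(B'-A')$ into $\hil_0$, and hence onto it, by a count of dimensions. So every $v\in\hil_0$ has the form $v=B'u=A'u$, and
$$P_0B'^{-1}v=P_0u=(A'|_{\hil_0})^{-1}v.$$
Thus $(A'|_{\hil_0})^{-1}$ is a normal compression of $B'^{-1}$, which proves the claim.

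By Theorem \ref{thm:main} and M\"obius invariance, $\ca$ is therefore imbeddable in $\cb$ if and only if $\ca$, with $k$ copies of $\infty$ added, interlaces with $\cb$ on a curve $Q$ of bidegree $k$. Here the condition (\ref{eq:balance}) at $\infty$, which reads $\delta(\infty)=-2k$, follows from the conditions at the finite points, because $\delta$ sums to zero.

A polynomial of total degree at most $k$ has bidegree $k$, so the condition in the theorem is sufficient. Conversely, if $\delta(\infty)=-2k$, then the curve $|w|^{2k}Q(1/w)$ has at least $2k$ arc ends at $w=0$. So this polynomial vanishes there to order at least $k$. In the notation (\ref{eq:curve}) this means that $c_{jl}=0$ whenever $(k-j)+(k-l)<k$, that is, $Q$ has total degree at most $k$. \qed

\section{Appendix}

The following proposition gives a negative answer to the question of Glebsky and Rivera mentioned in the introduction.

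\begin{prop}
For every $n$ there are sets $\ca,\cb\subset\mc$ of $n$ points each such that $|\#(\ca\cap I)-\#(\cb\cap I)|\leq3$ for every disk $I$, while all normal matrices with these spectra satisfy
$$\rank(B-A)\geq\sqrt{2n+1}-1.$$
\end{prop}

\begin{proof}
Choose $n$ disjoint open disks $U_1,\dots,U_n$ such that no circle meets four of them. Sufficiently small disks around points in general position will do. Pick $\alpha_j,\beta_j\in U_j$. If a disk $I$ contains exactly one of $\alpha_j,\beta_j$, then its boundary meets $U_j$. So the first property holds for every such choice.

The polynomials (\ref{eq:curve}), together with $0$, form a real vector space of dimension $(r+1)^2$, and a non-zero polynomial cannot vanish on an open set. We can therefore choose the $2n$ points one after the other so that they are distinct and lie on no curve of bidegree $r$ with $(r+1)^2\leq2n$. By Theorem \ref{thm:main} they lie on a curve of bidegree $\rank(B-A)$, and so $(\rank(B-A)+1)^2\geq2n+1$.
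\end{proof}

\end{document}
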